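\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{con}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Torus actions of large rank]{Torus actions of large rank on projective and symplectic manifolds with second Betti number one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We classify the complex projective $n$-folds of Picard number one on which a torus of dimension greater than $n/2$ acts effectively. We also determine the fixed point data, the cohomology ring and the Chern classes of all closed symplectic $2n$-manifolds with $b_2=1$ carrying an effective Hamiltonian action of such a torus.
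\end{abstract}
\maketitle

\section{Introduction}
This paper deals with large torus actions on projective manifolds of Picard number one and on their symplectic counterparts.

Let $X$ be a smooth complex projective variety of dimension $n$. The \emph{rank} of $X$ is the largest dimension $r$ of an algebraic torus acting effectively on $X$, and $n-r$ is its \emph{complexity}. Assume that $X$ has Picard number one. If the complexity is zero, then $X$ is a projective space. Liendo and S\"uss \cite{LS} showed that complexity one adds only the quadrics $Q^3$ and $Q^4$, and Hausen, Hische and Wrobel \cite{HHW} studied a special class of varieties of higher complexity. Recently Ghirlanda and Hausen \cite{GH} proved, using Cox rings, that $r\le n/2+1$ unless $X=\PP^n$, and that equality holds exactly for the even dimensional quadrics and the Grassmannians $\Gr(2,m)$.

At $r=n/2$ continuous families appear: the Fano--Mukai fourfolds of genus $10$ have rank two and depend on one parameter \cite{PZ}. The problem left open is therefore to describe the whole range $r>n/2$. Our first result solves it.

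\begin{thm}\label{alg}
A smooth complex projective variety of dimension $n\geq 1$ and Picard number one has rank greater than $n/2$ if and only if it is isomorphic to one of the varieties of Table $1$.
\end{thm}

\begin{center}
{\bf Table 1}
\[
\begin{array}{|c|c|c|c|}\hline
X & n & \text{rank} & \text{conditions}\\ \hline\hline
\PP^n & n & n & n\ge 1\\ \hline
Q^n & n & \lfloor n/2\rfloor+1 & n\ge 3\\ \hline
\Gr(2,m) & 2m-4 & m-1 & m\ge 5\\ \hline
Z & 5 & 3 & \\ \hline
\Gr(3,6) & 9 & 5 & \\ \hline
\end{array}
\]
\end{center}

Here $Z$ is the smooth hyperplane section of $\Gr(2,5)$. It parametrizes the planes of $\C^5$ which are isotropic for a skew form of rank four, and it is the only variety of the table which is not homogeneous.

\begin{cor}
A smooth projective variety of Picard number one, complexity two and dimension at least five is $Q^5$, $Q^6$, $Z$ or $\Gr(2,5)$.
\end{cor}

The same problem can be posed for Hamiltonian actions on closed symplectic manifolds with $b_2=1$, where no Cox ring is available. Tolman \cite{To} treated real dimension six. Godinho, Lindsay and Sabatini \cite{GLS} treated $T^2$-actions with six fixed points in real dimension eight. Holmes \cite{Ho} classified the graphs of Hamiltonian GKM manifolds of pseudoindex at least $n$. The next theorem, from which Theorem \ref{alg} will be deduced, makes no assumption on the dimension, the fixed point set or the first Chern class.

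\begin{thm}\label{symp}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$ with $b_2(M)=1$, endowed with an effective Hamiltonian action of a compact torus $T$ of dimension $r>n/2$. Then there are a variety $S$ of Table $1$, a holomorphic action of $T$ on $S$, and a diffeomorphism $M^T\to S^T$ preserving the isotropy weights. Moreover $M$ is simply connected and has the integral cohomology ring and the Chern classes of $S$. In particular, if $r>n/2+1$ then $M$ is homotopy equivalent to $\PP^n$.
\end{thm}

We expect $Z$ and $\Gr(3,6)$ to be accidents of low dimension. The Grassmannians $\Gr(3,m)$, which have rank $n/3+2$, suggest the following statement, which is not proved here.

\begin{con}
A smooth projective $n$-fold of Picard number one and rank greater than $n/3+2$ is $\PP^n$, $Q^n$ or $\Gr(2,m)$.
\end{con}

The proof goes by induction on the faces of the moment polytope. The submanifold over a facet has again $b_2=1$, and it inherits the inequality $r>n/2$ unless it is a hypersurface. In the algebraic setting this descent was used by Buczy\'nski, Wi\'sniewski and Weber \cite{BWW}, and it is also the scheme of \cite{GH}. We then determine the slice representations at the vertices of one facet, and show that they determine everything else. The only tools are convexity and the congruences between weights at different fixed points. One of them, Lemma \ref{exch}, is a weight count in the spirit of Kaneyama's splitting theorem \cite{Ka}, on which \cite{GH} relies. The results of \cite{GH} are not used.

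Section 2 contains the general lemmas and sets up the induction. Sections 3, 4 and 5 are divided according to the facets which occur, and determine the weights at the vertices. In Section 6 we deal with the other fixed points and prove Theorem \ref{symp}. Theorem \ref{alg} is proved in Section 7. The weights and the facets of the models are collected in the Appendix (Tables I and II).

\section{Preliminaries}
Let $(M,\omega)$ be closed and connected, with $b_2=1$ and with an effective Hamiltonian action of a torus $T$ of dimension $r\ge1$. Dimensions of symplectic manifolds are from now on complex dimensions, and $n=\dim M$. We scale $\omega$ so that $[\omega]$ is a primitive integral class. Let $\Lambda\subset\mathfrak t^*$ be the weight lattice; it is generated by the weights at any fixed point.

We recall some standard facts \cite{At,GS,Ki,GGK}. The image $\Delta$ of the moment map $\mu$ is the convex hull of $\mu(M^T)$, and it has dimension $r$. For every face $G$ of $\Delta$, the set $M_G=\mu^{-1}(G)$ is a connected component of the fixed point set of a subtorus. At a vertex, the weights generate the tangent cone of $\Delta$. Every component of $\mu$ is a Morse--Bott function with even indices, which is perfect over $\Q$ and whose local minima are global. After translating $\mu$, there is an equivariant line bundle $L$ with $c_1(L)=[\omega]$ whose weight at a fixed component $C$ is $-\mu(C)$. We call $\mu(C)\in\Lambda$ a \emph{fixed value}.

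\subsection{Weights as points of the polytope}
If $C$ is a fixed component with value $q$ and weights $w_1,\dots,w_n$, zeros included, we consider the multiset
\[
Y(C)=\{q,\ q+w_1,\dots,q+w_n\}.
\]
For a vertex $p$ of $\Delta$ we put $Y(p)=Y(M_p)$, and $m_p(y)$ denotes the multiplicity of $y$ in $Y(p)$. Two points, or two multisets, are \emph{congruent modulo} $w$ if they have the same image in $\mathfrak t^*/\Z w$. The \emph{stratum} of a non-zero weight $w$ at $C$ is the component of $M^{\ker w}$ containing $C$.

\begin{lem}\label{strat}
Let $N$ be the stratum of $w$ at $C$, and let $q=\mu(C)$.
\begin{enumerate}
\item Every fixed component $C'\subset N$ has its value in $q+\Z w$, and $Y(C')\equiv Y(C)$ modulo $w$.
\item The point $q+w$ lies in $\Delta$. If it lies on a face which does not contain $q$, then it is the value of a fixed component of $N$.
\end{enumerate}
\end{lem}
\begin{proof}
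The group $\ker w$ has character group $\Lambda/\Z w$. Its representations on the fibres of $L$ and of $(TM\oplus\C)\otimes L^{-1}$ are constant along $N$, which gives (1). The segment $\mu(N)$ ends, in the direction of $w$, at a fixed value $q+dw$ with $d\ge1$. This gives (2), since in the last situation $d=1$.
\end{proof}

Two distinct vertices $p,u$ are called \emph{adjacent} if $u\in Y(p)$. They need not span an edge.

\begin{lem}\label{adj}
Adjacency is symmetric. If $p,u$ are adjacent, then $Y(p)\equiv Y(u)$ modulo $u-p$, and $m_p(u)\le m_u(u)$.
\end{lem}
\begin{proof}
By Lemma \ref{strat}, the stratum $N$ of $u-p$ at $M_p$ has exactly two fixed components $M_p$ and $M_u$, and its non-zero weights are $\pm(u-p)$. This proves the first two assertions. A suitable component of $\mu|_N$ has minimum $M_u$, of dimension $m_u(u)-1$, and has index $2m_p(u)$ along $M_p$. As $N$ has non-zero cohomology in degree $2m_u(u)$, the inequality follows.
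\end{proof}

Write $c_1(M)=(n+1-\sigma)[\omega]$. The equivariant extensions of the two sides differ by a constant, so
\begin{equation}\label{sum}
\sum_{y\in Y(C)}y=\sigma\,\mu(C)+\mathrm{const}.
\end{equation}

\begin{lem}\label{sphere}
Let $p$ be a vertex such that $M_p$ is a point, and let $w=\chi-p$ be a weight at $p$ which is not parallel to any of the other $n-1$ weights. Then there are integers $d\ge1$ and $a_u$, for $u\in Y(p)-\{p,\chi\}$, such that
\[
p+dw\in\Delta,\qquad u+a_uw\in\Delta,\qquad \sum a_u=(\sigma-2)d+2.
\]
\end{lem}
\begin{proof}
The stratum of $w$ is a sphere. At its second pole the multiset consists of $p+dw$, $p+(d-1)w$ and points $u+a_uw$. Now apply \eqref{sum}.
\end{proof}

\begin{lem}\label{exch}
Let $p,u_1,\dots,u_j$ be distinct vertices, and let $B,B_1,\dots,B_j$ be multisets in $\Delta$ with $B\equiv B_i$ modulo $p-u_i$. Suppose that a point $s$ has greater multiplicity in every $B_i$ than in $B$. Then $B$ contains $j$ distinct points $s+a_i(p-u_i)$ with $a_i\in\Z\setminus\{0\}$. If $s$ and $u_i$ lie on a facet which does not contain $p$, then $a_i\ge1$.
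\end{lem}
\begin{proof}
The multiset $B$ must contain a point different from $s$ in the class of $s$ modulo $p-u_i$. These points are distinct, because three vertices are never collinear. The sign of $a_i$ comes from $B\subset\Delta$.
\end{proof}

We shall often use the following remark.
\begin{itemize}
\item[$(*)$] Let $p_1,\dots,p_j$ be affinely independent, $j\ge3$, and let $z_{i+1}\equiv z_i$ modulo $p_{i+1}-p_i$ for all $i\in\Z/j$. Then $z_i=\chi+\beta p_i$ with $\chi$ and $\beta\in\Z$ independent of $i$.
\end{itemize}
Indeed, it suffices to add up the differences $z_{i+1}-z_i$.

\subsection{Faces}
\begin{lem}\label{face}
If $G$ is a face of positive dimension, then $b_2(M_G)=1$ and $[\omega]$ restricts to a primitive class.
\end{lem}
\begin{proof}
Take a component of $\mu$ with minimum $M_G$. It is perfect and $b_2(M_G)\ge1$, so no critical manifold has index two. Hence $H^2(M;\Z)\to H^2(M_G;\Z)$ is an isomorphism.
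\end{proof}

A quotient of $T$ of dimension $\dim G$ acts effectively on $M_G$, and the multisets of $M_G$ are the $Y(C)\cap G$.

\begin{lem}\label{pyr}
Let $N\subset M$ be a closed connected invariant symplectic submanifold and let $h$ be an affine function on $\mathfrak t^*$. Suppose that $h\circ\mu|_N$ has only two critical manifolds: a point $v$ at level $0$, all of whose weights in $N$ satisfy $dh(w)=1$, and a manifold $D$ at level $1$. Then $D$ is a hypersurface of $N$, equivariantly diffeomorphic to $\PP(T_vN)$. Under this diffeomorphism the normal bundle of $D$ is $\mathcal O(1)$, $[\omega]$ is the hyperplane class, and $\omega$ is an invariant symplectic deformation of the Fubini--Study form.
\end{lem}
\begin{proof}
Since $b_2(N)\neq0$, the index of $D$ is two. The gradient flow identifies the regular levels with a sphere in $T_vN$, on which the Hamiltonian flow is the Hopf action. The reduced space at level $t$ is $\PP(T_vN)$, with $t$ times the hyperplane class. It carries the Fubini--Study form for $t$ near $0$, and it tends to $(D,\omega)$ as $t\to1$.
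\end{proof}

We say that $M$ is of \emph{linear type} if $Y(C)$ is the same multiset for all the fixed components $C$. This is what happens for linear actions on $\PP^n$. The next lemma is a variant of a result of Delzant \cite{De}; compare also \cite[Corollary 2.14]{GH}.

\begin{lem}\label{codim1}
If $M_F$ has codimension one for some facet $F$, then $M$ is of linear type.
\end{lem}
\begin{proof}
Let $S^1\subset T$ be the circle fixing $M_F$, with moment map $h\circ\mu\ge0$ vanishing on $M_F$. Its normal weight along $M_F$ is $1$. Since $b_2=1$, the value at a fixed point of the equivariant Poincar\'e dual of $M_F$ is an affine function of $h$. It is non-zero on $M_F$ and zero elsewhere. So all the other fixed points of $S^1$ lie at one level, and they form the maximum $D$. From $b_2(M)=b_2(D)+1$ we see that $D$ is a point $v$.

If $-k$ were a weight of $S^1$ at $v$ with $k>1$, the component of $M^{\Z/k}$ through $v$ would reach $M_F$, which is impossible. So all these weights are $-1$. The group $H_2(M;\Z)$ is generated by a gradient sphere, whose area is $h(\mu(v))$; thus $h(\mu(v))=1$, and Lemma \ref{pyr} applies to $1-h$. Let $w_1,\dots,w_n$ be the weights of $T$ at $v$. A fixed component in $M_F=\PP(T_vM)$ has value $\mu(v)+w_i$ and weights $-w_i$ and $w_j-w_i$, $j\ne i$. Its multiset is that of $v$.
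\end{proof}

Let $S\neq\PP^n$ be a variety of Table 1. We say that $M$ is of \emph{type $S$} if all its fixed values are vertices and, in suitable affine coordinates, $\Delta$ and the multisets $Y(p)$ are those given for $S$ in Table I. The type of a face $G$ is the type of $M_G$. Our goal is the following

\begin{prop}\label{main}
If $n\le 2r-1$, then $M$ is of linear type or of one of the types of Table {\rm I}.
\end{prop}

We argue by induction on $r$. By Lemma \ref{codim1} we may assume that every $M_F$, $F$ a facet, has codimension at least two. In particular $r\ge2$.

\subsection{The case $r=2$}
Here $n=3$ and the manifolds over the edges are spheres. A fixed component over an interior point has three non-zero weights. So all the fixed points are isolated, and there are $2+b_2+b_4=4$ of them. At a vertex $p_i$, the multiset $Y(p_i)$ consists of $p_i$, the two neighbouring vertices and a point $z_i$. The weight $z_i-p_i$ points into the interior, and its stratum is a sphere.

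Suppose that $\Delta$ is a triangle. The three spheres end at the interior fixed point, of value $q$, so $z_i=p_i+(q-p_i)/d_i$. The congruence $z_i\equiv z_j$ modulo $p_i-p_j$ gives $d_i=d_j$ and $1-1/d_i\in\Z$. Hence $z_i=q$ and $M$ is of linear type.

Suppose that $\Delta$ is a quadrilateral $p_1p_2p_3p_4$. The spheres lie over the diagonals, so $z_1=p_1+(p_3-p_1)/d$ and $z_2=p_2+(p_4-p_2)/d'$. If $d=d'=1$, then $M$ is of linear type. Otherwise we compare distances from the line $p_1p_2$ in the congruence $\{p_4,z_1\}\equiv\{p_3,z_2\}$. We find that $d=d'$, that $z_1\equiv z_2$ and that $p_3p_4$ is parallel to $p_1p_2$. The same holds for every edge, so $\Delta$ is a parallelogram and $z_2-z_1=(1-2/d)(p_2-p_1)$. Thus $d=2$, and $M$ is of type $Q^3$.

\subsection{Notation for the inductive step}\label{notation}
Let now $r\ge3$. For a facet $F$ we have $\dim M_F\le n-2\le 2(r-1)-1$, so Proposition \ref{main} holds for $M_F$. The codimension $k$ of $M_F$ satisfies $k\le n-(r-1)\le r$. If $F$ is not linear, then $k\le3$, and $k=2$ when $F$ is of type $Q^{2s-1}$, $Z$ or $\Gr(3,6)$.

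For a vertex $p$ of $F$, let $Y_F(p)$ be the multiset of the $k$ points of $Y(p)$ outside $F$. It encodes the slice representation of $M_F$ at $p$. For adjacent vertices of $F$ these multisets are congruent. The \emph{height} is an affine function which vanishes on $F$ and is positive on $\Delta\setminus F$.

A \emph{ridge} of $F$ is a facet $G$ of $F$, and the \emph{neighbour} $F_G$ is the other facet of $\Delta$ containing $G$. For a vertex $p\in G$, the number of points of $Y_F(p)$ in $F_G$ is the codimension of $M_G$ in $M_{F_G}$. It is positive, and by Table II it can be one only if $F_G$ is linear. Let $\eta_G$ be any affine function whose maximum on $F$ is attained exactly on $G$. The equation of $F_G$ is a combination of $\eta_G$ and the height. Hence:
\begin{itemize}
\item[$(**)$] If $y,y'\in\Delta$ have the same height and $y\in F_G$, then $\eta_G(y')\le\eta_G(y)$, with equality if and only if $y'\in F_G$.
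\end{itemize}
Note also that if every vertex $p$ of a polytope $\Delta_0$ is a vertex of $\Delta$ with $Y(p)\subset\Delta_0$, then $\Delta=\Delta_0$, by comparison of the tangent cones.

In Sections 3--5 we prove that either $Y(p)$ does not depend on the vertex $p$, or $\Delta$ and the $Y(p)$ are as in Table I. In the latter case we say that $M$ has the \emph{vertex data} of the corresponding model.

\section{Facets of type $\Gr(3,6)$, $Z$ and $\Gr(2,m)$}
\subsection{The case $\Gr(3,6)$}
We show that no facet $F$ has this type. We would have $k=2$, and all the ridges would be of type $\Gr(2,5)$. By Table II all the neighbours are then of type $\Gr(2,6)$. So the difference of the two points of $Y_F(p)$ is a non-zero vector parallel to every ridge through $p$, which is absurd.

\subsection{The case $Z$}
This case does not occur either. Here $n=7$ and $k=2$, and we use on $F$ the coordinates of Table I. The neighbour $F'$ across the ridge of type $Q^3$ is again of type $Z$. It has the same description as $F$, with a new vector $f$ in place of $e_0$. Thus $Y_F(e_1\pm e_2)=\{f+e_1,f\pm e_2\}$.

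The multiset $Y_F(e_0+e_1)$ is congruent to these two multisets modulo $e_0\mp e_2$ respectively. This forces $Y_F(e_0+e_1)=\{f+e_1,f+e_0\}$, and similarly at the other vertices $e_0\pm e_i$. By $(**)$, the neighbour across the ridge spanned by the $e_0\pm e_i$ contains $f+e_0$ and not $f+e_1$. So it is linear, and $f+e_0$ is a vertex adjacent to the four points $e_0\pm e_i$. Interchanging $F$ and $F'$, it is also adjacent to the four points $f\pm e_i$. This gives eight weights, a contradiction.

\subsection{The case $\Gr(2,m)$, $m\ge5$}
We begin with a lemma which will also serve in the next section.

\begin{lem}\label{grass}
Let $m\ge5$ and $r=m-1$. Suppose that, in suitable coordinates, the facets $F_j=\{x_j=0\}$, $1\le j\le m$, of the polytope of $\Gr(2,m)$ are facets of $\Delta$. Suppose that they are of type $\Gr(2,m-1)$, except that for $m=5$ one of them may be of type $Q^5$. Then $M$ has the vertex data of $\Gr(2,m)$.
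\end{lem}
\begin{proof}
Every edge of the model lies in some $F_j$. So, for $p=e_a+e_b$, the multiset $Y(p)$ contains the $2m-3$ points of Table I. If $n=2m-4$ we are done. Otherwise $n=2m-3$ and there is one more point $z(p)$. By $(*)$, applied to the triangular faces, $z(p)=\chi+\beta p$ with $\sum\chi_j=2-2\beta$.

All the coordinates are non-negative on $\Delta$. Taking $p\in F_j$, we get $\chi_j\ge0$, with equality only if $F_j$ is of type $Q^5$. Hence $\beta\le0$. Taking $p\notin F_j$, we get $\chi_j\ge-\beta$. Therefore $2-2\beta\ge-m\beta$, and $\beta=0$.

At most one $\chi_j$ vanishes, so at most one is $\ge1$. Choose $p=e_a+e_b$ with $\chi_a,\chi_b<1$. The weight $w=\chi-p$ is not parallel to an edge, and $\sigma=m-3$ by \eqref{sum}. Lemma \ref{sphere} gives $\sum a_u=(m-5)d+2>0$. On the other hand, for $u=e_b+e_j$ the $a$-th coordinate of $u+a_uw$ is $a_u(\chi_a-1)$, so $a_u\le0$; the same holds for $u=e_a+e_j$. This is a contradiction.
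\end{proof}

Let now $F$ be of type $\Gr(2,m)$ with $m\ge5$, and let $F_j$ be the neighbour across the ridge $G_j=\{x_j=0\}$. By Table II and 3.1, $F_j$ is of type $\Gr(2,m)$. The affine symmetries of $G_j$ are the permutations of the coordinates, possibly composed with the central symmetry when $m=5$. Hence there are two possibilities for the points of $Y_F(e_a+e_b)$ in $F_j$:
\begin{itemize}
\item[(A)] they are $f_j+e_a$ and $f_j+e_b$;
\item[(B)] $m=5$, and they are $g_j-e_c$ and $g_j-e_d$, where $\{a,b,c,d,j\}=\{1,\dots,5\}$.
\end{itemize}
Here $f_j$ and $g_j$ do not depend on $a,b$. Since $k\le3$, at each vertex of $G_i\cap G_j$ the pairs given by $F_i$ and $F_j$ have a common point.

Suppose that $F_i$ is of kind (A) and $F_j$ of kind (B), and let $a,b,c$ be the other indices. The vertex $e_a+e_b$ gives
\[
g_j-f_i\in\{e_a+e_c,\ e_b+e_c,\ e_a+e_i,\ e_b+e_i\}.
\]
The three sets obtained by permuting $a,b,c$ have empty intersection. So all the $F_j$ are of the same kind.

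If the kind is (A), then $f_i-f_j\in\{0,\pm(e_a-e_b)\}$ for all distinct $a,b\notin\{i,j\}$. So $f_i=f_j$. Calling this vector $e_{m+1}$, we see from Lemma \ref{grass} that $M$ has the vertex data of $\Gr(2,m+1)$.

If the kind is (B), then $n\le9$ and
\[
g_i-g_j\in\{0,\ e_j-e_i,\ e_j-e_c,\ e_c-e_i\}\quad\text{for all } c\notin\{i,j\}.
\]
So $g_i-g_j$ is $0$ or $e_j-e_i$. By $(*)$, either $g_j=g$ for all $j$, or $g_j=g-e_j$ for all $j$. In the first case the vertex $g-e_c$ is adjacent to six vertices $e_a+e_b$ and to four vertices $g-e_d$, which contradicts $n\le9$. In the second case choose coordinates in which $e_a+e_b$ becomes $e_a+e_b+e_6$ and $g-e_j-e_c$ becomes $e_a+e_b+e_d$. Then $F_1,\dots,F_5$ are the facets $x_j=0$, $j\le5$, of the polytope of $\Gr(3,6)$. They contain all its vertices and edges, and so they provide nine weights at each vertex. Thus $M$ has the vertex data of $\Gr(3,6)$.

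\section{Facets of quadric type}
We may now assume that every facet is linear or of quadric type. In this section some facet $F$ is of quadric type. We take its centre as the origin, and put $g=\dim F=r-1$. A ridge $G$ is a simplex with $g$ vertices, and we take for $\eta_G$ a linear function equal to $1$ on $G$. If $F_G$ is linear, a vertex of $F_G$ outside $G$ is called an \emph{apex} over $G$. If $F_G$ is of quadric type with centre $c/2$, then $Y_F(u)$ contains $c-v$ for all distinct vertices $u,v$ of $G$.

\begin{lem}\label{apex}
Let $s$ be an apex over $G$. The vertices of $F$ adjacent to $s$ are exactly those of $G$. For distinct vertices $u,v$ of $G$, the multiset $Y(s)$ contains a point
\[
y_{uv}=-u+b_{uv}(s-v),\qquad b_{uv}\ge1.
\]
The only possible coincidences among these points are $y_{uv}=y_{vu}=s-u-v$.
\end{lem}
\begin{proof}
Since $F_G$ is linear, $s$ is adjacent to every vertex $u$ of $G$. Suppose that it is adjacent to $-u$. As $u\in Y(s)$ and $u\notin Y(-u)$, Lemma \ref{exch} gives a point $u+b(s+u)\in\Delta$ with $b\ge1$. The linear function which equals $1$ on $F_G$ takes the value $1+2b$ there, a contradiction. Now $-u\in Y(v)$ and $-u\notin Y(s)$, so Lemma \ref{exch} yields $y_{uv}$. The last assertion follows from the linear independence of $s$ and the vertices of $G$.
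\end{proof}

\subsection{The case $g\ge4$}
An apex would give $\binom g2\le n-g\le g+1$, which is false. So all the neighbours are of quadric type. Then $g-1\le k\le3$, and $Y_F(u)$ consists of the points $c-v$. Fix a vertex $v\ne u$ of $G$, and let $G'$ be obtained from $G$ by replacing $v$ with $-v$. By $(**)$, the only point of $Y_F(u)$ in $F_{G'}$ is $c-v$. Hence $F_{G'}$ is linear, a contradiction.

\subsection{The case $g=2$}
Here $F$ is of type $Q^3$, $k=2$ and $n=5$. Let $s$ be an apex over an edge $[u,v]$. Since $0$ is not a fixed value, $0\notin Y(s)$ by Lemma \ref{strat}. But $0$ lies in $Y(u)$ and in $Y(v)$, so $Y(s)$ contains points $\lambda(s-u)$ and $\lambda'(s-v)$ with $\lambda,\lambda'\ge1$. They are different from $y_{uv}$ and $y_{vu}$. As $Y(s)$ has six elements, we get
\begin{equation}\label{six}
Y(s)=\{s,\ u,\ v,\ s-u-v,\ \lambda(s-u),\ \lambda'(s-v)\}.
\end{equation}

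Suppose that the neighbour across $[u,v]$ is of type $Q^3$, so that $Y_F(u)=\{c-v,c/2\}$. Let $\varphi$ be the linear function equal to $1$ on the neighbour across $[u,-v]$. From $\varphi(c-v)\le1$ we get $\varphi(c/2)\le0$. So this neighbour is linear, with apex $c-v$. But $Y(c-v)$ contains $c/2$, whose height is half that of $c-v$. This contradicts \eqref{six}.

So the four neighbours are linear, and by Lemma \ref{apex} their apexes are distinct. Let $s,s'$ be the apexes over $[u,v]$ and $[u,-v]$. Then $Y(u)=\{u,v,-v,0,s,s'\}$. Comparing with \eqref{six} modulo $s-u$, and with its analogue for $s'$ modulo $s'-u$, we find integers such that
\[
s'=\lambda'(s-v)+t(s-u),\qquad s=\lambda''(s'+v)+t'(s'-u).
\]
The heights give $\lambda'+t=\lambda''+t'=1$. Substituting one equation into the other, we get $\lambda'=\lambda''$ and $t+t'=0$. Hence $t=0$ and $s'=s-v$. By symmetry $\lambda=\lambda'=1$, and the four apexes are $s$, $s-u$, $s-v$ and $s-u-v$. Writing $u=e_1+e_2$, $v=e_1-e_2$ and $s=e_0+e_1$, we obtain the vertex data of $Z$.

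\subsection{The case $g=3$}
Here $n\le7$, and $F$ is of type $Q^4$ or $Q^5$. If some facet is of type $Q^5$ we take it as $F$, and then $k=2$. In any case every neighbour of $F$ is linear or of type $Q^4$. The four triangles through a vertex cannot all have an apex, because these apexes would be distinct and $k\le3$. So there is a triangle $G=\{u,v,w\}$ such that $F_G$ is of type $Q^4$, with centre $c/2$. We have
\[
Y_F(u)=\{c-v,\ c-w,\ z(u)\},
\]
and similarly for $v$ and $w$. The third point is present only if $k=3$, and then $z(p)=\chi+\beta p$ on $G$ by $(*)$.

\smallskip\noindent{\bf \S1 The point $c-w$ is an apex over $G'=\{u,v,-w\}$.}
By $(**)$, the points $c-u$ and $c-v$ do not lie in $F_{G'}$. Suppose that $F_{G'}$ is of type $Q^4$, with centre $c'/2$. Then
\[
\{c-w,z(u)\}=\{c'+w,c'-v\},\qquad \{c-w,z(v)\}=\{c'+w,c'-u\}.
\]
This gives $c'=c-2w$, $\beta=1$ and $z(w)=c-u-v-w$. For the triangle $H=\{-u,-v,w\}$, the three points of $Y_F(w)$ have the same height and the same value of $\eta_H$. So they all lie in $F_H$, which must then be linear. Its apex $c-u$ is adjacent to $v$, against Lemma \ref{apex}.

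Thus $F_{G'}$ is linear. If it did not contain $c-w$, its apex would be $z(u)=z(v)$. Then $\beta=0$, and this apex would be adjacent to $w$, again against Lemma \ref{apex}.

\smallskip\noindent{\bf \S2 The neighbour across $G''=\{u,-v,-w\}$ contains $c-v$ and $c-w$.}
By $(**)$ it contains both or neither. Suppose that it contains neither. Then it is linear with apex $z=z(u)$. Put $s=c-w$. By Lemma \ref{apex}, $z$ is not adjacent to $v$, so $z\ne s$ and $z\neq z(v)$. Write $Y_F(-w)=\{s,z,y\}$. Modulo $v+w$ we have $\{z,y\}\equiv\{c-u,z(v)\}$, and $z\not\equiv z(v)$ because their difference is a non-zero multiple of $u-v$. Hence
\[
z=c-u-\lambda(v+w),\qquad y\not\equiv c-u \pmod{v+w}.
\]
The points $s,z,y$ have the same height, and $\eta_{G''}(z)>\eta_{G''}(c-v)$ gives $\lambda\ge2$.

By \S1, the multiset $Y(s)$ contains
\[
s,\quad u,\quad v,\quad -w,\quad c-u,\quad c-v,\quad y_{uv},\quad y_{vu}.
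\]
Modulo $s-u$ these points are congruent to
\[
u,\quad u,\quad v,\quad -w,\quad w,\quad u+w-v,\quad (b_{uv}-1)u-b_{uv}v,\quad -v.
\]
The point $z\in Y(u)$ is congruent to $-\lambda v-(\lambda-1)w$, which is none of these. Since $Y(s)$ has eight elements, two points of the list must coincide. So $y_{uv}=y_{vu}=c-u-v-w$. Modulo $s+w=c$, this point is congruent to a point of $Y(-w)=\{-w,\pm u,\pm v,s,z,y\}$. The only possibility is $y=c-u-v-w$, which contradicts $y\not\equiv c-u$ modulo $v+w$.

\smallskip
Since $c-v$ is adjacent to $w$, it is not an apex over $G''$. So $F_{G''}$ is of type $Q^4$, and its centre is $(c-v-w)/2$. The same holds after permuting $u,v,w$. Choose affine coordinates in which
\[
u,\ v,\ w,\ -u,\ c-u\qquad\text{become}\qquad e_3+e_4,\ e_2+e_4,\ e_2+e_3,\ e_1+e_2,\ e_2+e_5.
\]
Then $F$ and its four neighbours of type $Q^4$ are the facets $x_j=0$ of the polytope of $\Gr(2,5)$. By Lemma \ref{grass}, $M$ has the vertex data of $\Gr(2,5)$.

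\section{Facets of linear type}
It remains to consider the case in which all the facets are linear. For a proper face $G$, let $A_G=Y(p)\cap G$, where $p$ is any vertex of $G$. Two vertices on a common facet are adjacent. We call a facet $F$ \emph{closed} if $A_{F'}\subset Y(p)$, with multiplicities, for all neighbours $F'$ and all vertices $p$ of $F$. Otherwise we call it \emph{open}.

\begin{lem}\label{open}
If $F$ is open, no vertex outside $F$ is adjacent to all the vertices of $F$.
\end{lem}
\begin{proof}
There are a ridge $G$, a point $s\in F_G\setminus F$ and a vertex $p$ of $F$ such that $m_p(s)<m_u(s)$ for all the vertices $u$ of $G$. Suppose that $z\notin F$ is adjacent to all the vertices $v$ of $F$, and put $B(v)=Y_F(v)-\{z\}$. By Lemma \ref{exch}, $B(p)$ contains distinct points $s+a_u(p-u)$, with $a_u\ge1$, one for each vertex $u$ of $G$. Since $G$ has at least $r-1$ vertices and $k\le r$, these points exhaust $B(p)$, and $k=r$. So $F$ is a simplex and $A_F$ is its set of vertices.

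Put $B(z)=Y(z)-A_F-\{z\}$. If $s\in B(z)$, Lemma \ref{exch} would give $r$ points in $B(p)$. So $s\notin B(z)$, and the same lemma gives $B(z)=\{s+a'_u(z-u)\}_u$. For $v\in F$, the points of $B(v)$ have the height of $s$. The congruence modulo $z-v$ therefore yields $B(v)=\{s+a'_u(v-u)\}_u$. Taking $v=p$ we get $a'_u=a_u$. For $v\in G$ these points lie in the linear facet $F_G$, so $B(v)$ does not depend on $v\in G$. Summing the points of $B(v)$ we obtain $\sum a_u=0$, a contradiction.
\end{proof}

If $F$ is closed and $F'$ is a neighbour, a vertex of $F$ outside $F'$ is adjacent to all the vertices of $F'$. So $F'$ is closed. Hence the facets are either all closed or all open.

\subsection{The case of closed facets}
We prove that $Y(p)$ does not depend on the vertex $p$.

First, $A_E\subset Y(p)$ for every facet $E$ and every vertex $p$. If not, let $s$ have multiplicity $m$ in $A_E$ and smaller multiplicity in some $Y(p)$. Passing from neighbour to neighbour, we find a facet $F$, a ridge $G$ and a vertex $p$ of $F$ such that $m_p(s)<m\le m_u(s)$ for all the vertices $u$ of $G$. Let $K$ be the largest multiset contained in $Y_F(v)$ for all the vertices $v$ of $F$. It contains $A_{F'}\setminus F$ for every neighbour $F'$. Lemma \ref{exch}, applied to the multisets $Y_F(v)-K$, gives $k-|K|\ge r-1$. So $K=\{z\}$ and $k=r$. Then $F$ is a simplex, and $\Delta$ is the simplex with base $F$ and last vertex $z$. Hence $E$ is $F$ or a neighbour of $F$, and this contradicts the closedness of $F$.

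In particular any two vertices are adjacent, and $m_p(u)=m_u(u)$ by Lemma \ref{adj}. Let $p$ and $u$ be the minimum and the maximum of a generic linear function. The only two distinct points of $\Delta$ which are congruent modulo $u-p$ are $p$ and $u$. So $Y(p)=Y(u)$, and \eqref{sum} gives $\sigma=0$.

Let now $p$ be a vertex of a facet $F$, and let $u$ be a vertex of maximal height over $F$. Two distinct points of $\Delta$ congruent modulo $u-p$ have the form $y$, $y+u-p$ with $y\in F$. Hence
\[
0=\sum_{y\in Y(p)}y-\sum_{y\in Y(u)}y=\sum_{y\in F}\bigl(m_u(y)-m_p(y)\bigr)(u-p).
\]
All the coefficients are non-negative, because $A_F\subset Y(u)$. So they vanish, and $Y(p)=Y(u)$. Thus $Y$ is constant on the vertices of each facet, and hence on all the vertices.

\subsection{The case of open facets}
We prove that $M$ has the vertex data of a quadric. By Lemma \ref{exch} every facet has $k\ge r-1$, so $|A_F|\le r+1$.

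\smallskip\noindent{\bf \S1 Some facet has $|A_F|=r$.}
Let $|A_F|=r+1$, so that $k=r-1$. Some ridge $G$ misses two points of $A_F$, since otherwise these $r+1$ points would be affinely independent. Let $s$ be a vertex of $F_G$ outside $F$. By Lemma \ref{open}, some vertex $p$ of $F$ is not adjacent to $s$. Then $Y_F(p)=\{s+a_v(p-v)\}_v$, where $v$ runs over the $r-1$ vertices of $G$ and $a_v\ge1$.

Suppose that $A_{F_G}\setminus F$ has a second element $s'$, possibly equal to $s$. For each vertex $u$ of $G$, the congruence between $Y_F(u)$ and $Y_F(p)$ gives $s'-s=a_v(u-v)$ for some $v\ne u$. This cannot hold for two different vertices $u$. So $|A_{F_G}|=r$.

\smallskip\noindent{\bf \S2 The neighbours of such a facet.}
Let $A_F=\{p_1,\dots,p_r\}$. Let $F_i$ be the neighbour which misses $p_i$, and choose a vertex $s_i$ of $F_i$ outside $F$. It is adjacent to $p_j$ for $j\ne i$, and by Lemma \ref{open} it is not adjacent to $p_i$. So the $s_i$ are distinct, and by Lemma \ref{exch}
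\begin{align*}
Y_F(p_i)&=\{s_j\}_{j\ne i}+\{z_i\},\\
Y(s_i)&=\{s_i\}+\{p_j\}_{j\ne i}+\{t_{ij}\}_{j\ne i}+\{y_i\},\qquad t_{ij}=p_i+b_{ij}(s_i-p_j),\quad b_{ij}\ge1.
\end{align*}
The points $z_i$ and $y_i$ are present only if $n=2r-1$.

Modulo $p_i-p_j$ we have $\{s_j,z_i\}\equiv\{s_i,z_j\}$. Call the pair $\{i,j\}$ \emph{regular} if $s_j=s_i+a_{ij}(p_i-p_j)$ for an integer $a_{ij}$. In that case $a_{ij}\ge1$, since $s_i,p_j\in F_i$. If the pair is not regular, then $z_i-s_i$ is a non-zero multiple of $p_i-p_j$. So the irregular pairs are disjoint. We claim that
\begin{equation}\label{cross}
s_i=c-p_i\ \text{ for some } c,\quad\text{and the $s_i$ are pairwise adjacent.}
\end{equation}

Assume first $r\ge4$. The graph of regular pairs is a complete graph minus a matching, so any two of its edges lie on a cycle. By $(*)$ we have $s_i=c-ap_i$. Let $i,j,l$ be distinct. Modulo $s_i-p_j$, the point $s_l\in Y(p_j)$ is congruent to $p_j+a(p_i-p_l)$. The only points of $Y(s_i)$ which can be congruent to it are $y_i$ and $t_{il}$. The latter occurs only if $a=b_{il}=1$, and then $t_{il}=s_l$. For fixed $i,j$, at most one $l$ can correspond to $y_i$, so $a=1$. If $b_{il}\ne1$, then $y_i\equiv s_l$ modulo $s_i-p_j$ for two values of $j$, so $y_i=s_l$. This proves \eqref{cross}.

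Assume now $r=3$. We first show that if $\{2,3\}$ is regular, then $s_2$ and $s_3$ are adjacent. Suppose that they are not, and put $a=a_{23}$, $b=b_{32}$. Modulo $s_3-p_1$ we have
\[
\{t_{31},t_{32},y_3\}\equiv\{p_3,s_2,z_1\},
\]
where $t_{31}\equiv p_3$, $t_{32}\equiv p_3+b(p_1-p_2)$ and $s_2\equiv p_1+a(p_3-p_2)$. If $t_{32}\equiv s_2$, then $a=b=1$ and $t_{32}=s_2$, which is excluded. So $t_{32}\equiv z_1$ and $y_3\equiv s_2$, and $t_{32}$ is the only point of $Y(s_3)$ congruent to $z_1$.

Some facet contains $p_1$, $s_3$ and $z_1$. Indeed, if $z_1\notin F_3$, then $F_3$ is the triangle $p_1p_2s_3$. The other facet through the edge $[p_1,s_3]$ contains a further point of $Y(p_1)\cap Y(s_3)$, and this can only be $z_1$. Therefore $z_1\in Y(s_3)$, and $z_1=t_{32}=p_3+b(s_3-p_2)$. Symmetrically $z_1=p_2+b'(s_2-p_3)$, and the heights give $b'=b$. Subtracting, we get $b(a-1)=1$. So $b=1$, $a=2$ and $z_1=(s_2+s_3)/2$. The facet containing $z_1$ then contains $s_2$ and $s_3$, a contradiction.

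At most one pair is irregular, so we may assume that $\{1,3\}$ and $\{2,3\}$ are regular. Then $s_1$ and $s_2$ are among $t_{31},t_{32},y_3$. So one of them, say $s_2$, is some $t_{3l}$; this forces $l=2$ and $a_{23}=1$. Suppose that $a_{13}\ne1$. Then $s_1=y_3$, and $\{1,2\}$ is irregular by $(*)$. The displayed congruence gives $z_1\equiv s_1$ modulo $s_3-p_1$, whereas $z_1-s_1$ is a non-zero multiple of $p_1-p_2$. This is impossible. So $a_{13}=1$, all the pairs are regular, and \eqref{cross} holds.

\smallskip\noindent{\bf \S3 The remaining weight.}
Take $c/2$ as the origin. The points $\pm p_i$ span a cross-polytope $O$, which is the unit ball of the $\ell^1$-norm $\|\cdot\|$ in the basis $p_1,\dots,p_r$. For each vertex $p$ of $O$, the multiset $Y(p)$ contains all the vertices of $O$ except possibly $-p$. If $n=2r-2$, we have the vertex data of $Q^n$. Otherwise there is one more point, and by $(*)$ it has the form $z(p)=\chi+\beta p$.

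Suppose that $\Delta\ne O$. Then for some $p$ the segment $[p,z(p)]$ is an edge of $\Delta$ and $z(p)\notin O$. A facet through this edge contains a second vertex $p'$ of $O$. Hence $z(p)\in Y(p')$, so $z(p)=z(p')$ and $\beta=0$. The vertex $\chi$ is then adjacent to all the $p_i$, against Lemma \ref{open}.

So $\Delta=O$. From $\chi+\beta O\subset O$ we get either $\beta=0$, or $\beta=\pm1$ and $\chi=0$. Since $z(p_i)\ne\pm p_i$ for all $i$, we have $\beta=0$, and $\chi$ is not a vertex. By \eqref{sum}, $\sigma=1$. Let $\chi_u$ be the coordinate of $\chi$ along the vertex $u$, so that $|\chi_u|<1$. Choose $p$ with $\chi_p\le0$. The weight $w=\chi-p$ is not parallel to any other weight at $p$. For $u\ne\pm p$ and $a\neq0$ we have
\[
\|u+aw\|\ge|a|+|1+a\chi_u|>1.
\]
So in Lemma \ref{sphere} all the $a_u$ vanish, and $d=2$. Then $1\ge\|2\chi-p\|=1+2\|\chi\|$. Hence $\chi=0$, and $M$ has the vertex data of $Q^{2r-1}$.

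\section{The remaining fixed points}
We now complete the inductive step, and then prove Theorem \ref{symp}.

\subsection{The case of the vertex data of Table I}
We must show that every fixed value is a vertex. The fixed values lie in $p+\Lambda$, where $p$ is a vertex and $\Lambda$ is generated by the weights at $p$. By inspection, the only such point of $\Delta$ which is not a vertex is $0$, for $Q^{2s-1}$ and for $Z$. For $Z$ it lies on a facet of type $Q^3$, so it is not a fixed value.

For $Q^{2s-1}$, let $C$ be a fixed component with value $0$. Its non-zero weights are vertices $u$ of $\Delta$. The stratum of such a weight contains $M_u$, where it has the single weight $-u$. So it is a sphere, and $-u$ is not a weight at $C$. Thus the weights at $C$ lie in an orthant, and $C$ is a local minimum of a non-constant component of $\mu$. This is impossible over an interior point.

\subsection{The case of a constant multiset}
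Suppose that $Y(p)=A$ for all the vertices $p$. Call a fixed component $C$ \emph{standard} if $Y(C)=A$; we must show that all of them are. By induction the facets are linear, so all the fixed values on $\partial\Delta$ belong to $A$.

Let $C$ be a non-standard component on which a generic component of $\mu$ is as small as possible, and let $q=\mu(C)$. Let $W$ be the set of the weights at $C$ whose stratum contains a standard component. Since $q$ is not a vertex, there is a negative weight at $C$, and it belongs to $W$. We have $Y(C)\equiv A$ modulo each $w\in W$. Let $V$ be the span of $W$, and let $\rho=\dim V\ge1$.

We claim that $\rho=r$. Suppose that a vertex $y$ is the only maximum of a linear function which vanishes on some $w\in W$. Then the line $y+\R w$ meets $\Delta$ only at $y$. So $y\in Y(C)$, and by Lemma \ref{strat} we get $y-q\in W$. In particular $y\in q+V$.

Assume $\rho<r$. The image of $\Delta$ in $\mathfrak t^*/V$ has at least $r-\rho$ vertices different from the image of $q$. Let $G$ be the face of $\Delta$ over one of them, and let $w_1,\dots,w_\rho\in W$ be a basis of $V$. The face $G$ is the set of maxima of a linear function vanishing on $V$. We can perturb this function generically so that it has prescribed signs on $w_1,\dots,w_\rho$; its maximum is then a vertex of $G$. Different signs give different vertices, because otherwise a convex combination would vanish on some $w_i$, while $G$ does not meet $q+V$. So $G$ has at least $2^\rho$ vertices. Moreover $A$ has as many points in $q+V$ as $Y(C)$, hence at least $\rho+1$. Therefore
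\[
2^\rho(r-\rho)+\rho+1\le n+1\le 2r,
\]
that is, $(2^\rho-2)(r-\rho)\le\rho-1$. This forces $\rho=1$ and equality everywhere. Then the image of $q$ is a vertex, and $\Delta\cap(q+V)$ is an edge containing exactly two points of $Y(C)$. The manifold over this edge is a sphere, so $q$ is a vertex. This contradiction proves the claim.

Consider a non-zero finitely supported function on $\R^j$ whose sum vanishes along every line parallel to a coordinate axis. It is positive at no fewer than $2^{j-1}$ points: indeed it is non-zero on two hyperplanes $x_j=\mathrm{const}$, and one argues by induction. This applies, with $j=r$, to the difference of the multiplicities in $Y(C)$ and in $A$.

On the other hand, $Y(C)$ and $A$ have at least $r$ common points. To see this, fix $w\in W$. The image of $\Delta$ in $\mathfrak t^*/\R w$ has at least $r$ vertices. The face over each of them meets $A$, hence it meets $Y(C)$. By Lemma \ref{strat} it contains a point of $Y(C)$ which is a fixed value (if the face contains $q$, take $q$), and this point belongs to $A$. So $n+1\ge r+2^{r-1}$, which exceeds $2r$ for $r\ge3$. This contradiction completes the proof of Proposition \ref{main}.

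\subsection{Proof of Theorem \ref{symp}}
Suppose that $M$ is of type $S\ne\PP^n$. The weights generate $\Lambda$, so $T$ is identified with the torus acting on $S$. The fixed points are isolated, so $M$ has only even cells and is simply connected. At each fixed point the weights are primitive in $\Lambda$ and pairwise independent. For such a Hamiltonian action, $H_T^*(M;\Z)$ is the ring of the families $(f_p)_{p\in M^T}$ in $\mathrm{Sym}\,\Lambda$ such that $f_p-f_q$ is divisible by $w$ whenever $p$ and $q$ are the poles of a sphere with weight $w$ \cite[Theorem 3.1]{HHH}. The ring $H^*(M;\Z)$ is its quotient by the ideal generated by $\Lambda$, and the Chern classes are given by the elementary symmetric functions of the weights. All these data are the same for $M$ and $S$.

Suppose that $M$ is of linear type, with multiset $A$ and multiplicities $m(\chi)$. Given $\chi\in A$, choose $r$ vertices $v_i$ such that the $v_i-\chi$ are independent. Since $|A|\le2r$, one of them, say $v$, has $m(v)=1$ and is the only point of $A$ other than $\chi$ on the line $\chi v$. Every fixed component with value $\chi$ lies in the stratum of $\chi-v$ at $M_v$. By Lemma \ref{pyr} there is exactly one such component $C_\chi$, and it is $\PP^{m(\chi)-1}$, with $[\omega]$ the hyperplane class. So the fixed point set and the weights are those of the linear action on $\PP^n$ with weights $A$. By Morse theory, $M$ has one cell in each even real dimension.

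Let $m(\chi)\ge2$ and $\chi'\in A$, $\chi'\ne\chi$. The line $\ell=\chi\chi'$ contains at least three elements of $A$. Among $r-1$ vertices which are independent modulo $\ell$ there is therefore one, $v$, such that $m(v)=1$ and $v$ is the only point of $A\setminus\ell$ in the plane $\Pi$ spanned by $\ell$ and $v$. Apply Lemma \ref{pyr} to the component through $M_v$ of the fixed point set of the subtorus which annihilates the direction of $\Pi$. It shows that the part of $TM|_{C_\chi}$ of weight $\chi'-\chi$ is $\mathcal O(1)^{\oplus m(\chi')}$.

Hence $TM\oplus\C$ and $\bigoplus_{\chi\in A}L\otimes\C_\chi$ have the same equivariant Chern classes on $M^T$. The restriction to $M^T$ is injective in rational equivariant cohomology \cite{Ki}, and $H^*(M;\Z)$ has no torsion. So $c(M)=(1+[\omega])^{n+1}$. The Euler characteristic is $n+1$, so $\int_M\omega^n=1$, and $[\omega]$ generates the ring $H^*(M;\Z)$. A cellular map $M\to\PP^n\subset\PP^\infty$ classifying $[\omega]$ is then a homotopy equivalence. Finally, all the other models have $r\le n/2+1$. \qed

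\section{Projective varieties}
We prove Theorem \ref{alg}. The varieties of Table 1 have Picard number one, and they carry the torus actions of Table I or the standard action on $\PP^n$.

Conversely, let $X$ have Picard number one and rank $r>n/2$. It is covered by rational curves, namely closures of $\C^*$-orbits, so it is a Fano manifold. Thus $X$ is simply connected, and $H^2(X;\Z)=\mathrm{Pic}\,X$ is generated by an ample line bundle $L$. The action of the compact torus $T$ is Hamiltonian for an invariant K\"ahler form in $c_1(L)$. Let $S$ be the model given by Theorem \ref{symp}.

If $S=\PP^n$ or $S=Q^n$, then $-K_X=(n+1)L$ or $-K_X=nL$, and $X\cong S$ by the theorem of Kobayashi and Ochiai \cite{KO}. If $S=Z$, then $n=5$, $-K_X=4L$ and $L^5=5$. By Fujita's theorem \cite{Fu}, a del Pezzo manifold of degree five is a linear section of $\Gr(2,5)$, so $X\cong Z$.

Let $S=\Gr(k,m)$, with $k=2$ or $(k,m)=(3,6)$. For $k=2$ the conclusion is due to \cite{GH}; the following argument covers both cases. By the Kodaira vanishing theorem and the holomorphic Lefschetz formula \cite{AB}, the $T$-modules $H^0(X,L^j)$ and $H^0(S,\mathcal O(j))$ are isomorphic for $j\ge0$. So $H^0(X,L)$ has a basis of eigenvectors $f_I$, indexed by the subsets with $k$ elements. Moreover, the three products $f_If_J$ which occur in a three-term Pl\"ucker relation are linearly dependent, since their weight has multiplicity two.

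Each fixed point has an invariant open neighbourhood which is equivariantly isomorphic to its tangent space \cite{BB}. On the neighbourhood of the point $I$, the section $f_I$ is a non-zero constant. Hence $|L|$ has no fixed base point, and so no base point at all. It defines a finite morphism $\phi$.

Take $I=\{1,\dots,k\}$. On its neighbourhood the functions $f_J/f_I$ are non-zero polynomials with the weights of the minors of a $k\times(m-k)$ matrix. They are therefore $1$, coordinates $z_{aj}$ with $a\le k<j$, quadrics
\[
q_{ab,jl}=\alpha\,z_{aj}z_{bl}-\beta\,z_{al}z_{bj},
\]
and, for $\Gr(3,6)$, one cubic $g$. In particular $\phi$ is birational onto its image.

The subvariety over the octahedral face on which only $x_a,x_b,x_j,x_l$ vary is a smooth quadric, by the case already treated. The displayed identity is its equation, so $\alpha\beta\ne0$. Put $\gamma(ab,jl)=\beta/\alpha$. The linear dependence of $z_{bp}q_{ab,jl}$, $z_{bj}q_{ab,lp}$ and $z_{bl}q_{ab,jp}$ means that
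\[
\gamma(ab,jl)\,\gamma(ab,lp)=\gamma(ab,jp),
\]
and the same holds in the row indices. So $\gamma$ defines a character of the lattice spanned by the tensors $(e_a-e_b)\otimes(e_j-e_l)$. It extends to $\Z^k\otimes\Z^{m-k}$. Rescaling the $z_{aj}$ by this extension, we may assume that $\gamma=1$, and that the $q_{ab,jl}$ are the minors of order two.

For $\Gr(3,6)$, the dependence of $f_{124}f_{456}$, $f_{145}f_{246}$ and $f_{146}f_{245}$ shows that $z_{34}\,g$ is a combination of the independent polynomials
\[
P_1=q_{23,45}\,q_{13,46},\qquad P_2=q_{23,46}\,q_{13,45}.
\]
We have $P_1-P_2=\pm z_{34}\det(z_{aj})$, and $P_1$ is not divisible by $z_{34}$. So $g$ is a multiple of the determinant.

In both cases $\phi(X)$ is the Grassmannian in its Pl\"ucker embedding. A finite birational morphism onto a normal variety is an isomorphism, so $X\cong S$. \qed

\section{Appendix}
In Table I the torus is the diagonal torus of the orthogonal or of the general linear group, modulo the kernel of the action, and $e_I=\sum_{i\in I}e_i$. For $Z$ it is the torus acting on $\C^5$ with weights $e_0,\pm e_1,\pm e_2$, where $e_0$ corresponds to the kernel of the skew form. The multisets at the other vertices of $Z$ are obtained by signed permutations of $e_1,e_2$. Note that $\Gr(2,4)=Q^4$.

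\begin{center}
{\bf Table I:} Vertex data of the models
\end{center}
{\small
\[
\begin{array}{|l|c|l|}\hline
\text{type} & \text{vertices} & \text{multisets}\\ \hline\hline
Q^{2s-2},\ s\ge3 & \pm e_1,\dots,\pm e_s & Y(p)=\text{all the vertices except } -p\\ \hline
Q^{2s-1},\ s\ge2 & \pm e_1,\dots,\pm e_s & Y(p)=\text{all the vertices except } -p,\text{ and } 0\\ \hline
\Gr(2,m),\ m\ge5 & e_I,\ |I|=2 & Y(e_I)=\{e_J:\ |I\cap J|\ge 1\}\\ \hline
\Gr(3,6) & e_I,\ |I|=3 & Y(e_I)=\{e_J:\ |I\cap J|\ge 2\}\\ \hline
Z & \pm e_1\pm e_2, & Y(e_1+e_2)=\{e_1+e_2,\pm(e_1-e_2),0,e_0+e_1,e_0+e_2\}\\
 & e_0\pm e_1,\ e_0\pm e_2 & Y(e_0+e_1)=\{e_0\pm e_1,\ e_0\pm e_2,\ e_1\pm e_2\}\\ \hline
\end{array}
\]}

\begin{center}
{\bf Table II:} Facets of the models
\end{center}
\[
\begin{array}{|l|l|l|}\hline
\text{type} & \text{facets} & \text{codimensions}\\ \hline\hline
Q^{2s-2} & \PP^{s-1} & s-1\\ \hline
Q^{2s-1} & \PP^{s-1} & s\\ \hline
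\Gr(2,m) & \Gr(2,m-1)\ (x_j=0),\quad \PP^{m-2}\ (x_j=1) & 2,\ m-2\\ \hline
\Gr(3,6) & \Gr(2,5)\ (x_j=0 \text{ or } x_j=1) & 3\\ \hline
Z & Q^3\ (x_0=0),\quad \PP^3\ (x_0=1),\quad \PP^2 & 2,\ 2,\ 3\\ \hline
\end{array}
\]

\end{document}
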